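# LIST DECODING MONOTONE CODES AND UNIFORM HARDNESS AMPLIFICATION IN NP

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove a hardness amplification theorem for NP against uniform algorithms in which the final advantage is polynomially small.

- Fix any $\alpha>0$. We show that if every language in NP can be decided in randomized polynomial time on a $\frac12+n^{-1+\alpha}$ fraction of the inputs, then every language in NP can be decided on a $1-1/\mathrm{poly}(n)$ fraction. The best earlier theorem of this kind known to us, due to Trevisan (2005), requires a fraction $\frac12+(\log n)^{-\gamma}$ for a small constant $\gamma$.

- For every constant $c$, we construct a monotone code whose nearly balanced messages can be locally and approximately list decoded from agreement $\frac12+n^{-c}$. The running time and the list size are polynomial.

- Our decoder adapts the method of Gopalan, Guruswami and Raghavendra for tensor product codes, which guesses the codeword on a small random grid. We reduce to codewords of rank one. For these, a grid of constant side suffices, and the cost of the guess is singly exponential in the number of factors.

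## 1. INTRODUCTION

Hardness amplification turns a function that efficient algorithms get wrong on a few inputs into one that they can barely predict. The standard tool is Yao's XOR Lemma [18], which replaces $f$ by the parity of its values at several independent points. This tool is not available inside NP, which is not known to be closed under parity. The values of $f$ must instead be combined by a *monotone* function.

An amplification proof can be read as a decoding algorithm [14]. The truth table of $f$ is the message, the amplified function is its encoding, and an algorithm with a small advantage is a heavily corrupted received word. At such noise rates the decoder can only output a list of candidates for $f$. Against circuits, the length of this list hardly matters, since the right candidate can be hard-wired. A uniform algorithm has to generate the whole list, so it needs a list of polynomial length.

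**Definition 1.1.** *(Success probability)* A language $L$ is *solvable with success $s(n)$* if some randomized polynomial time algorithm $A$ satisfies $\Pr[A(x)=L(x)]\geqslant s(n)$ for all sufficiently large $n$. The probability is over a uniform $x\in\{0,1\}^n$ and the coins of $A$.

**Definition 1.2.** *(Monotone code)* A map $f\mapsto \mathrm{Amp}(f)$ between Boolean functions is an *explicit monotone code* if $\mathrm{Amp}(f)(\sigma)=C(f(x_1),\dots,f(x_\ell))$, where the monotone circuit $C$ and the points $x_1,\dots,x_\ell$ can be computed from $\sigma$ in polynomial time.

If $f$ is in NP then so is $\mathrm{Amp}(f)$: one guesses witnesses for enough of the points $x_i$ to satisfy $C$.

### 1.1. Amplification in NP: Prior work and motivation.

1.1.1. *Circuits.* O'Donnell [12] showed how to amplify within NP against circuits. His combining function is a recursive majority followed by tribes, and it reaches $\frac12+n^{-1/2+\alpha}$ for balanced functions. Healy, Vadhan and Viola [7] generated the inputs to this function pseudorandomly. For balanced functions they reached $\frac12+n^{-c}$ for every $c$. Both proofs rely on polynomially many bits of advice.

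1.1.2. *Uniform algorithms.* Trevisan [14, 15] proved that if all of NP is solvable with success $\frac12+(\log n)^{-\gamma}$, for a small constant $\gamma>0$, then all of NP is solvable with success $1-1/\mathrm{poly}(n)$. The logarithm comes from trying all values of an advice string of length $\mathrm{poly}(1/\varepsilon)$, where $\varepsilon$ is the advantage. Buresh-Oppenheim, Kabanets and Santhanam [3] introduced monotone codes and gave a second proof. They identified brute-force decoding as the obstacle to a smaller advantage. Gopalan and Guruswami [4] studied the problem for deterministic algorithms, and [2] surveys the area.

Impagliazzo, Jaiswal, Kabanets and Wigderson [9, 10] gave direct product and XOR decoders with lists of size $\mathrm{poly}(1/\varepsilon)$. These amplify to an inverse polynomial advantage, but the resulting language needs parallel queries to an NP oracle. To our knowledge, reaching an inverse polynomial advantage within NP has remained open.

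1.1.3. *Tensor products.* Our starting point is the list decoder of Gopalan, Guruswami and Raghavendra [5] for tensor product codes. It samples a few rows and columns, guesses the codeword on the resulting grid, and uses the guess to recover the rest. The number of guesses is exponential in the number of cells. Iterating the decoder gives a list bound that is doubly exponential in the number of factors. For binary codes, they improve their bounds by first reducing to codewords of low rank, which have short descriptions. We use both ideas.

### 1.2. Summary of the main results.

We settle the problem above, reaching advantage $n^{-1+\alpha}$ for every $\alpha>0$. For balanced languages we reach every inverse polynomial, against algorithms with $O(\log n)$ bits of advice.

The link with tensor codes is that the AND of $M$ values of a function $F$ is the rank one tensor $F^{\otimes M}$. A grid of side $q$ has $q^M$ cells, but the tensor is determined on it by only $qM$ values of $F$. We show that a constant $q$ suffices, so for $M=O(\log n)$ the guess has polynomial cost.

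**Organization.** Section 2 states our results and outlines the decoder. Section 3 decodes rank one tensors, and Section 4 reduces a pseudorandom tribes function to that case. Section 5 adds the recursive majority layer and completes the code. Section 6 gives the applications to NP.

## 2. OUR RESULTS

Expectations over finite sets are uniform unless stated otherwise. We write $\langle u,v\rangle=\mathbb{E}[uv]$ and $\|u\|^2=\langle u,u\rangle$. Boolean functions take values in $\{0,1\}$, and the *density* of $f$ is $\mathbb{E}f$. Logarithms are to base $2$.

A *predictor* for $f$ is a randomized procedure that uses fresh coins on every call. Its *error* is the probability that it disagrees with $f$, over a uniform input and its coins. We have not tried to optimize any constants.

### 2.1. Uniform amplification.

**Theorem 2.1.** *Let $0<\alpha<1$. Suppose that every language in NP is solvable with success $\frac12+n^{-1+\alpha}$. Then for every constant $a$, every language in NP is solvable with success $1-n^{-a}$.*

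The algorithms that we obtain accept an input only after finding a witness for it. The theorem rests on the following unconditional statement.

**Theorem 2.2.** *Fix integers $a,c\geqslant1$. For all sufficiently large $n$ and all $m\geqslant 1$, there is an explicit monotone code $\mathrm{Amp}$ that takes functions on $m$ bits to functions on at most $mn^{19a+2}$ bits and has the following decoder. The decoder is randomized and outputs an oracle procedure $P$. Suppose that*

$$\left|\mathbb{E}f-\tfrac12\right|\leqslant n^{-(19a+c+1)}$$

*and that $O$ is a predictor for $\mathrm{Amp}(f)$ with error at most $\frac12-n^{-c}$. Then with probability $n^{-O_{a,c}(1)}$, the procedure $P^O$ is a predictor for $f$ with error at most $n^{-a}$.*

*The encoding, the decoder and $P$ are uniform in $m,n$ and run in time $(mn)^{O_{a,c}(1)}$.*

Repeating the decoder polynomially many times gives a list that contains a good predictor with high probability. It is important that the bound on the input length does not depend on $c$. A language is called *balanced* if it contains exactly half of the strings of each positive length.

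**Corollary 2.3.** *Let $L\in\mathrm{NP}$ be balanced and let $a,c\geqslant1$ be integers. There is a language $L'\in\mathrm{NP}$ with the following property. If $L'$ is solvable with success $\frac12+n^{-c}$, then a randomized polynomial time algorithm, given $1^n$, outputs a list of predictors for $L$ at length $n$. For large $n$, with probability at least $1-2^{-n}$, one of them has error at most $n^{-a}$.*

**Comparison to earlier bounds.** Theorem 2.1 has the same conclusion as Trevisan's theorem, with the advantage in the hypothesis reduced from $(\log n)^{-\gamma}$ to $n^{-1+\alpha}$. Corollary 2.3 matches the inverse polynomial advantage of [7]. It needs only $O(\log n)$ bits of advice to name the good list element. This advice may depend on the coins, as in [16].

We do not reach exponent $1$ in Theorem 2.1. An arbitrary language must first be balanced to within the desired advantage. We store the balancing parameter in the input length $N$, which can hold only about $\log N$ bits.

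### 2.2. Decoding rank one tensors.

An *estimator with range $B$* for a real function $v$ is a randomized procedure that, on input $z$, returns a number in $[-B,B]$ with expectation $v(z)$. Set $\beta=2^{-41}$.

**Theorem 2.4.** *Let $F:\{0,1\}^m\to\{0,1\}$ have density $p\geqslant\frac13$, and let $\varphi=F/\sqrt p$. Let $0<\tau\leqslant B$. Suppose that $v:(\{0,1\}^m)^M\to\mathbb{R}$ has an estimator with range $B$ and satisfies*

$$|\langle v,\varphi^{\otimes M}\rangle|\geqslant\max\left(\tau,\ e^{-\beta M}\|v\|\right).$$

*Then with probability $2^{-O(M)}(\tau/B)^3$, the algorithm* GRIDDECODE *outputs a predictor for $F$ with error at most $2^{-30}$. The predictor makes $O((B/\tau)^2)$ calls to the estimator.*

The correlation here is measured relative to $\|v\|$. We will apply the theorem to a function of very small norm.

2.2.1. *Decoder overview.* The code applies a recursive majority to $f$, giving a function $F$. It then takes an OR of many tribes, each of which is an AND of $w=O(\log n)$ values of $F$. This is the combining function of [12]. As in [7], the tribes are generated from a short seed, though we use only bounded independence.

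The decoder has three parts.

1. It isolates a constant number of tribes. The received word has norm at most $1$, and its components on different sets of tribes are orthogonal. Hence some component is well correlated, relative to its own norm, with the AND of those tribes. This component can be estimated without knowing any value of $F$.
2. It applies Theorem 2.4, which predicts $F$ with a small constant error.
3. It undoes the majority gates one level at a time, halving the error at each level.

Each part relies on guesses that are correct with probability $1/\mathrm{poly}(n)$.

## 3. DECODING RANK ONE TENSORS

In this section we prove Theorem 2.4. Let $Y=\{0,1\}^m$, and set

$$q=2^{40},\qquad \eta=2\beta+1/q=2^{-39},\qquad \zeta=2^{-24}\tau .$$

The algorithm samples a grid in the first $j-1$ coordinates and guesses that the codeword equals $1$ on all of it. It then averages $v$ over the grid and reads $F$ off coordinate $j$.

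---

**Algorithm 1.** GRIDDECODE

**Input:** $m,M,\tau,B$ and an estimator for $v$.

**Output:** A predictor for $F$.

1. Choose $j\in[M]$ uniformly.
2. For each $i<j$, choose a list $T_i$ of $q$ independent uniform points of $Y$. Choose uniform $y_{j+1},\dots,y_M\in Y$. These choices define
$$\psi(y)=\mathop{\mathbb{E}}_{t_1\in T_1,\dots,t_{j-1}\in T_{j-1}}v(t_1,\dots,t_{j-1},y,y_{j+1},\dots,y_M).$$
3. Choose $\vartheta$ uniformly among the nonzero multiples of $\zeta$ in $[-B,B]$.
4. Output the following predictor. On input $y$, compute by sampling a value $\hat\psi$ that is within $\zeta$ of $\psi(y)$ with probability at least $1-2^{-31}$. Answer $1$ if and only if $\hat\psi/\vartheta>1$.

---

By Chebyshev's inequality, $O((B/\tau)^2)$ samples suffice in Step 4. Call the grid *positive* if $F=1$ at every point of every $T_i$. This happens with probability at least $3^{-qM}$.

To analyze a positive grid, let $T_1,\dots,T_M$ be lists of $q$ independent uniform points of $F^{-1}(1)$. Put $v_0=v$, and for $1\leqslant j\leqslant M$ define two functions on $Y^{M-j}$:

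$$v_j(\cdot)=\frac{\sqrt p}{q}\sum_{t\in T_j}v_{j-1}(t,\cdot),\qquad v_j^*(\cdot)=\mathop{\mathbb{E}}_{y\in Y}\varphi(y)\,v_{j-1}(y,\cdot).$$

For fixed $T_1,\dots,T_{j-1}$, the mean of $v_j$ over $T_j$ is $v_j^*$. Let $N_j=\mathbb{E}\|v_j\|^2$, where the expectation is over the lists.

We will locate a step at which $N_j$ barely drops, as in Levin's proof of the XOR Lemma [11] (see also [6]). Following the norms of the *sampled* averages is what permits a constant $q$. These averages may be far from the true ones. We only compare the two at a single step, and relative to the current norm.

**Claim 3.1.** *For $0\leqslant j\leqslant M$ we have $N_j\geqslant\langle v,\varphi^{\otimes M}\rangle^2$. For $j\geqslant1$ we also have*

$$N_j\leqslant\mathbb{E}\|v_j^*\|^2+N_{j-1}/q .$$

*Proof.* By induction on $j$, the mean of $\langle v_j,\varphi^{\otimes(M-j)}\rangle$ is $\langle v,\varphi^{\otimes M}\rangle$. Since $\|\varphi\|=1$, the first bound follows from Cauchy–Schwarz.

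Now fix $T_1,\dots,T_{j-1}$. Then $v_j$ is an average of $q$ independent vectors with mean $v_j^*$. Each of them has expected squared norm

$$p\mathop{\mathbb{E}}_{t\in F^{-1}(1)}\|v_{j-1}(t,\cdot)\|^2\leqslant\|v_{j-1}\|^2 .$$

Therefore $\mathbb{E}_{T_j}\|v_j\|^2\leqslant\|v_j^*\|^2+\|v_{j-1}\|^2/q$. Averaging over the earlier lists gives the second bound. □

**Claim 3.2.** *There is an index $j$ with the following property. Conditioned on choosing this $j$ and a positive grid, with probability at least $\eta\tau^2/(2B^2)$ we have*

$$(3.1)\qquad \langle\psi,\varphi\rangle^2-(1-2\eta)\|\psi\|^2\geqslant\eta\tau^2/2 .$$

*Proof.* Claim 3.1 and the hypothesis give $N_M\geqslant e^{-2\beta M}N_0$. So some $j$ satisfies $N_j\geqslant e^{-2\beta}N_{j-1}\geqslant(1-2\beta)N_{j-1}$. For this $j$, Claim 3.1 gives $\mathbb{E}\|v_j^*\|^2\geqslant(1-\eta)N_{j-1}$.

Let $Z$ be the left side of (3.1). Observe that

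$$v_{j-1}(y,y_{j+1},\dots,y_M)=p^{(j-1)/2}\psi(y).$$

Averaging over the grid and $y_{j+1},\dots,y_M$, we get

$$p^{j-1}\,\mathbb{E}Z=\mathbb{E}\|v_j^*\|^2-(1-2\eta)N_{j-1}\geqslant\eta N_{j-1}\geqslant\eta\tau^2 .$$

Thus $\mathbb{E}Z\geqslant\eta\tau^2$. Since $Z\leqslant\|\psi\|^2\leqslant B^2$ always holds, the claim follows. □

**Claim 3.3.** *Suppose (3.1) holds. With probability at least $\zeta/(3B)$ over $\vartheta$, the predictor has error at most $2^{-30}$.*

*Proof.* Let $\kappa=\langle\psi,\varphi\rangle/\sqrt p$, the mean of $\psi$ on $F^{-1}(1)$. Then $|\kappa|\leqslant B$, and (3.1) gives $|\kappa|\geqslant\tau\sqrt{\eta/2}=16\zeta$. The function $\kappa F$ is the orthogonal projection of $\psi$ onto $\varphi$. So (3.1) also gives

$$\|\psi-\kappa F\|^2=\|\psi\|^2-\langle\psi,\varphi\rangle^2\leqslant2\eta\|\psi\|^2\leqslant4\eta\kappa^2 .$$

Hence $|\psi(y)-\kappa F(y)|\leqslant|\kappa|/4$ for all but a $64\eta=2^{-33}$ fraction of the points $y$.

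With probability at least $\zeta/(3B)$ we have $|\vartheta-\kappa/2|\leqslant\zeta$, and then $\frac7{16}\leqslant\vartheta/\kappa\leqslant\frac9{16}$. Consider a point $y$ satisfying the inequality above, at which the estimate is accurate. If $F(y)=1$ then $\hat\psi/\kappa\geqslant\frac{11}{16}$. If $F(y)=0$ then $\hat\psi/\kappa\leqslant\frac5{16}$. The answer is correct in both cases, so the error is at most $2^{-33}+2^{-31}$. □

*Proof of Theorem 2.4.* By Claims 3.2 and 3.3, the algorithm succeeds with probability at least

$$\frac1M\cdot3^{-qM}\cdot\frac{\eta\tau^2}{2B^2}\cdot\frac{\zeta}{3B}=2^{-O(M)}(\tau/B)^3 .\qquad\square$$

## 4. REDUCING TRIBES TO THE RANK ONE CASE

Fix an integer $c\geqslant1$. Throughout this section $n$ is sufficiently large in terms of $c$, and implied constants may depend on $c$. Set

$$r=2c+3,\qquad t=2r+2,\qquad w=\lceil(c+2)\beta^{-1}\ln n\rceil .$$

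Let $S$ be an integer within $1$ of $2^w(\ln2)/n$, chosen by a fixed efficient rule. Note that $n^{c+2}\leqslant2^w\leqslant n^{O(1)}$.

Let $F:\{0,1\}^m\to\{0,1\}$ have density $p$, where $|p-\frac12|\leqslant n^{-c-1}$. Identify $(\{0,1\}^m)^w$ with the field $K$ of size $2^{mw}$. This field can be constructed deterministically in polynomial time [13]. Fix distinct elements $\xi_1,\dots,\xi_S\in K$. For a *seed* $\sigma\in K^t$ and $s\in[S]$, define

$$z_s(\sigma)=\sum_{i=1}^{t}\sigma_i\xi_s^{\,i-1},\qquad y_s(\sigma)=F^{\otimes w}(z_s(\sigma)),\qquad h(\sigma)=\bigvee_{s\in[S]}y_s(\sigma).$$

For a uniform seed, the points $z_s$ are uniform and $t$-wise independent. The encoding of $F$ uses $n$ independent seeds:

$$H(\sigma^1,\dots,\sigma^n)=h(\sigma^1)\vee\dots\vee h(\sigma^n).$$

This is an explicit monotone code, and $H$ has $ntwm$ input bits.

Write $\pi=p^w$, $\lambda=S\pi$ and $\rho=\mathbb{E}h$. Since $\pi=2^{-w}(1+O(wn^{-c-1}))$ and $w=O(\log n)$, we have

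$$(4.1)\qquad n\lambda=\ln2+o(n^{-c}),\qquad\text{and in particular}\quad\lambda\leqslant1/n .$$

For $J\subseteq[S]$, let $z_J=(z_s)_{s\in J}$, and set

$$y_J=\prod_{s\in J}y_s,\qquad\bar y_J=\prod_{s\in J}(y_s-\pi).$$

Let $\mathcal J$ be the family of sets $J\subseteq[S]$ with $1\leqslant|J|\leqslant r$. It has at most $S^r=n^{O(1)}$ members.

Let $O$ be a predictor for $H$, and let $o\in[-1,1]$ be the expected value of $2O-1$ on a given input.

---

**Algorithm 2.** TRIBESDECODE

**Input:** $m,n$ and the predictor $O$.

**Output:** A predictor for $F$.

- **Phase 1** (Isolating a seed). Choose uniform $i\in[n]$ and $\sigma^1,\dots,\sigma^{i-1}$. These choices define
$$u(\sigma)=\mathop{\mathbb{E}}_{\sigma^{i+1},\dots,\sigma^n}o(\sigma^1,\dots,\sigma^{i-1},\sigma,\sigma^{i+1},\dots,\sigma^n).$$

- **Phase 2** (Isolating a few tribes). Choose a uniform $J\in\mathcal J$. This defines
$$u_J(z_J)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,\mathbb{E}[u\mid z_{J'}].$$

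- **Phase 3** (Decoding the tensor). Run GRIDDECODE on $v=u_J$, with $M=w|J|$, $B=2^r$ and $\tau=n^{-c-2}3^{-wr}$.

---

The function $u_J$ has an efficient estimator with range $2^r$. Choose a uniform $J'\subseteq J$. Sample a uniform seed $\sigma$ with the prescribed values $z_{J'}$, using interpolation, and sample the later seeds uniformly. Call $O$ once and return $2^{|J|}(-1)^{|J\setminus J'|}(2O-1)$.

**Theorem 4.1.** *If $O$ has error at most $\frac12-n^{-c}$, then with probability $n^{-O(1)}$,* TRIBESDECODE *outputs a polynomial time predictor for $F$ with error at most $2^{-30}$.*

We first replace $h$ by a low degree polynomial in the $y_s$, and then analyze the phases in order.

**Lemma 4.2.** *Let $\tilde h=\sum_{J\in\mathcal J}(-1)^{|J|+1}y_J$. Then $\|h-\tilde h\|\leqslant(3/n)^{c+2}$. Moreover, $\mathbb{E}H=\frac12+o(n^{-c})$.*

*Proof.* Let $X=\sum_sy_s$. Truncated inclusion–exclusion gives the pointwise bound $|h-\tilde h|\leqslant\binom X{r+1}$. Expand the square of this bound as a sum over pairs of $(r+1)$-sets. A given $i$-set is the union of at most $3^i$ such pairs, and $i\leqslant2r+2=t$. So $t$-wise independence gives

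$$\mathbb{E}\binom X{r+1}^2\leqslant\sum_{i=r+1}^{2r+2}\binom Si3^i\pi^i\leqslant\sum_{i\geqslant r+1}\frac{(3\lambda)^i}{i!}\leqslant(3/n)^{r+1}.$$

This proves the first assertion, as $r+1=2(c+2)$.

Next, $|\rho-\mathbb{E}\tilde h|\leqslant\mathbb{E}\binom X{r+1}\leqslant\lambda^{r+1}$. The same bound holds for fully independent $y_s$, and $\mathbb{E}\tilde h$ is the same in the two settings. Hence $|(1-\rho)-(1-\pi)^S|\leqslant2\lambda^{r+1}$. By (4.1),

$$1-\mathbb{E}H=(1-\rho)^n=(1-\pi)^{Sn}+O(n^{-r})=e^{-n\lambda}+O(\pi+n^{-r})=\tfrac12+o(n^{-c}).\qquad\square$$

### 4.1. Phase 1.

Put $\varepsilon=n^{-c-1}/4$.

**Claim 4.3.** *With probability at least $\varepsilon$, we have $|\mathrm{Cov}(u,h)|\geqslant\varepsilon$.*

*Proof.* The hypothesis on $O$ says that $\mathbb{E}[o\cdot(2H-1)]\geqslant2n^{-c}$. By Lemma 4.2,

$$\mathrm{Cov}(o,H)=\tfrac12\mathbb{E}[o\cdot(2H-1)]+\left(\tfrac12-\mathbb{E}H\right)\mathbb{E}o\geqslant n^{-c}/2 .$$

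Revealing the seeds one at a time gives

$$H-\mathbb{E}H=\sum_{i=1}^n\chi_i\cdot(h(\sigma^i)-\rho),\qquad\chi_i=(1-\rho)^{n-i}\prod_{i'<i}(1-h(\sigma^{i'})).$$

Each $\chi_i$ lies in $[0,1]$ and depends only on $\sigma^1,\dots,\sigma^{i-1}$. Taking the inner product with $o$ shows that the mean of $|\mathrm{Cov}(u,h)|$ over Phase 1 is at least $n^{-c}/(2n)=2\varepsilon$. This quantity never exceeds $1$, so the claim follows. □

### 4.2. Phase 2.

The functions $u_J$ are the components of the Hoeffding decomposition [8], which remain orthogonal under bounded independence. Let $V_J$ be the space of functions of $z_J$ that have mean zero in each $z_s$, $s\in J$, when the other arguments are fixed. We view these as functions of the seed. Since $z_J$ is uniform on $K^{|J|}$, the function $u_J$ is the orthogonal projection of $u$ onto $V_J$.

If $J,J'\in\mathcal J$ are distinct, then $z_{J\cup J'}$ is also uniform. Averaging over an index that lies in only one of the two sets shows that $V_J\perp V_{J'}$. Bessel's inequality now gives

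$$(4.2)\qquad\sum_{J\in\mathcal J}\|u_J\|^2\leqslant\|u\|^2\leqslant1 .$$

Let $\varphi=F/\sqrt p$ and $\gamma_J=\langle u_J,\varphi^{\otimes w|J|}\rangle$.

**Claim 5.4's** role in the tensor decoder of [5] is to improve the advice; here the corresponding phase needs no advice at all, only the following choice of $J$.

**Claim 4.4.** *If $|\mathrm{Cov}(u,h)|\geqslant\varepsilon$, then some $J\in\mathcal J$ satisfies*

$$|\gamma_J|\geqslant n^{-c-2}\left(\|u_J\|+\pi^{|J|/2}\right).$$

*Proof.* Lemma 4.2 gives $\|h-\tilde h\|\leqslant\varepsilon/2$, so $|\mathrm{Cov}(u,\tilde h)|\geqslant\varepsilon/2$. Substitute $y_s=(y_s-\pi)+\pi$ in $\tilde h$. This gives

$$\tilde h=\mathbb{E}\tilde h+\sum_{J\in\mathcal J}c_{|J|}\,\bar y_J,\qquad c_i=\sum_{j=i}^r(-1)^{j+1}\binom{S-i}{j-i}\pi^{j-i}.$$

Each term of $c_i$ has absolute value at most $\lambda^{j-i}\leqslant1$, so $|c_i|\leqslant r$.

The function $\bar y_J$ lies in $V_J$. The difference $y_J-\bar y_J$ is a sum of terms that each omit some $z_s$ with $s\in J$, so it is orthogonal to $V_J$. Therefore

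$$\langle u,\bar y_J\rangle=\langle u_J,\bar y_J\rangle=\langle u_J,y_J\rangle=\pi^{|J|/2}\gamma_J .$$

We conclude that

$$(4.3)\qquad\sum_{J\in\mathcal J}\pi^{|J|/2}|\gamma_J|\geqslant\frac{\varepsilon}{2r}>2n^{-c-2}.$$

On the other hand, $\sum_{J\in\mathcal J}\pi^{|J|}\leqslant e^\lambda-1\leqslant1$. Together with (4.2) and Cauchy–Schwarz, this gives

$$\sum_{J\in\mathcal J}\pi^{|J|/2}\left(\|u_J\|+\pi^{|J|/2}\right)\leqslant2 .$$

Comparing with (4.3) proves the claim. □

### 4.3. Phase 3.

*Proof of Theorem 4.1.* By Claims 4.3 and 4.4, with probability at least $\varepsilon/|\mathcal J|$ the first two phases choose a set $J$ as in Claim 4.4. We have $M=w|J|\geqslant w$, so $e^{-\beta M}\leqslant n^{-c-2}$. We also have $\pi^{|J|/2}\geqslant3^{-wr}$. Hence

$$|\gamma_J|\geqslant\max\left(\tau,\ e^{-\beta M}\|u_J\|\right),$$

and Theorem 2.4 applies. Since $M=O(\log n)$ and $B/\tau=n^{O(1)}$, its success probability is $n^{-O(1)}$ and its predictor runs in polynomial time. □

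## 5. FROM CONSTANT ERROR TO INVERSE POLYNOMIAL ERROR

Majority was used for this part of the amplification in [12, 14, 15, 3]. We prove a version in which each level has constant cost. Let $k=2^{18}+1$, and for a Boolean function $f$ write

$$f^+(x_1,\dots,x_k)=\mathrm{Maj}(f(x_1),\dots,f(x_k)).$$

A *background* is a position $i\in[k]$ together with inputs for the other $k-1$ positions. It is *tied* if $f$ equals $1$ on exactly half of these inputs. Inserting $x$ into a tied background gives a point at which $f^+$ equals $f(x)$.

**Lemma 5.1.** *Suppose that $|\mathbb{E}f-\frac12|\leqslant1/k$, and let $C$ be a predictor for $f^+$ with error at most $\delta\leqslant2^{-30}$. Choose $17$ independent uniform backgrounds. Let $C'(x)$ be the majority of the answers of $C$ on $x$ inserted into each of them. With probability bounded below by an absolute positive constant, $C'$ is a predictor for $f$ with error at most $\delta/2$.*

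*Proof.* Let $I$ be the probability that a uniform background is tied, and put $d=(k-1)/2$. Then

$$I\geqslant\binom{2d}{d}4^{-d}\left(1-\frac4{k^2}\right)^d\geqslant\frac1{2\sqrt d}\cdot\frac34\geqslant\frac1{2\sqrt k}\geqslant2^{-11}.$$

Let $e(x)$ be the probability that $C$ errs on $x$ inserted into a uniform tied background. Then $\mathbb{E}e\leqslant\delta/I$. Call $x$ *bad* if $e(x)>\frac1{16}$.

We first show that few points are bad. Let $\nu=\min(\Pr[x\text{ is bad}],\,I/(16k))$. Choose a function $\mu$ with values in $[0,1]$ that is supported on the bad points and has mean $\nu$. Let $E$ indicate that $C$ errs on a uniform input $(x_1,\dots,x_k)$. For numbers $\mu_i\in[0,1]$ we have $\sum_i\mu_i\leqslant1+\sum_{i<i'}\mu_i\mu_{i'}$. Therefore

$$\frac{kI\nu}{16}\leqslant\mathbb{E}\Big[E\sum_{i=1}^k\mu(x_i)\Big]\leqslant\delta+\frac{k^2\nu^2}2\leqslant\delta+\frac{kI\nu}{32}.$$

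The first inequality counts, for each $i$, only the inputs whose background at position $i$ is tied. It follows that $\nu\leqslant32\delta/(kI)$.

If $\nu$ were equal to $I/(16k)$, we would get $\delta\geqslant I^2/512\geqslant1/(2048k)>2^{-30}$. So $\nu$ is the fraction of bad points, and it is at most $64\delta/\sqrt k\leqslant\delta/8$.

Now condition on all $17$ backgrounds being tied, which has probability $I^{17}$. If $x$ is not bad, the majority errs with probability at most $2^{17}e(x)^9\leqslant2^{-15}e(x)$. The expected error of $C'$ is thus at most $\delta/8+2^{-15}\delta/I\leqslant\delta/4$. By Markov's inequality, it is at most $\delta/2$ with probability at least $\frac12$. □

*Proof of Theorem 2.2.* Let $D=\lfloor a\log n\rfloor$, so that $k^D\leqslant n^{19a}$. Put $f_0=f$ and $f_{i+1}=f_i^+$. Define $\mathrm{Amp}(f)$ to be the function $H$ of Section 4, built from $F=f_D$. This is an explicit monotone code. Its input length is $ntw\cdot k^Dm$, which is at most $mn^{19a+2}$ for large $n$.

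The map that sends the density of $f_i$ to the density of $f_{i+1}$ fixes $\frac12$ and has derivative between $0$ and $k$. So for all $i\leqslant D$,

$$\left|\mathbb{E}f_i-\tfrac12\right|\leqslant k^D\left|\mathbb{E}f-\tfrac12\right|\leqslant n^{-c-1}\leqslant1/k .$$

The decoder runs TRIBESDECODE. By Theorem 4.1, with probability $n^{-O(1)}$ it obtains a predictor for $f_D$ with error at most $2^{-30}$. It then applies Lemma 5.1 $D$ times. With probability $2^{-O(D)}=n^{-O(1)}$, all these applications succeed. The result is a predictor for $f$ with error at most $2^{-30-D}\leqslant n^{-a}$. It calls the predictor for $f_D$ at most $17^D=n^{O(1)}$ times. □

## 6. AMPLIFICATION IN NP

*Proof of Corollary 2.3.* Let $b=19a+3$. At length $n^b$, for large $n$, let $L'$ be the encoding of $L$ at length $n$ given by Theorem 2.2 with parameters $a$ and $bc$. The encoding reads a prefix of the input, and the remaining bits are ignored. Let $L'$ be empty at all other lengths. Then $L'\in\mathrm{NP}$.

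An algorithm for $L'$ with the stated success, run with random padding, predicts the encoding with error at most $\frac12-n^{-bc}$. Repeating the decoder polynomially many times gives the list. □

Two more steps are needed for Theorem 2.1. We must balance the message, and we must use the list without knowing which element is good. We follow Trevisan [14, 15] in both. The balancing parameter is stored in the input length, and every list element is used to search for a witness.

### 6.1. Using the list.

Let $L\in\mathrm{NP}$, with witnesses of length $\ell=\ell(n)\geqslant1$. Let $\Lambda$ be the least power of two that exceeds $\ell$. For $x\in\{0,1\}^n$, $A\in\mathbb{F}_2^{\Lambda\times\ell}$, $g\in\mathbb{F}_2^\Lambda$ and $i,j\in[\Lambda]$, define $f(x,A,g,j,i)=1$ if $i\leqslant\ell$ and $x$ has a witness $\omega$ such that

- the first $j$ coordinates of $A\omega+g$ vanish, and
- $\omega_i=1$.

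Otherwise $f$ is $0$. The function $f$ is in NP. The next lemma is the search-to-decision reduction of Ben-David, Chor, Goldreich and Luby [1], which uses the isolation argument of Valiant and Vazirani [17].

**Lemma 6.1.** *Given a list of predictors for $f$, one of which has error at most $\delta$, one can decide $L$ at length $n$ with error at most $16\Lambda^2\delta+(7/8)^n$. The number of calls to each predictor is polynomial in $n$.*

*Proof.* On input $x$, repeat the following trial $n$ times for each predictor. Choose uniform $A,g$. For each $j$, form a candidate witness from the answers for $i=1,\dots,\ell$. Accept if any candidate is a valid witness. This never accepts an input outside $L$.

Consider the good predictor. Let $e(x)$ be the probability that it gives some wrong answer during one trial. Then $\mathbb{E}e\leqslant\Lambda^2\delta$. So $e(x)\leqslant\frac1{16}$ for all but a $16\Lambda^2\delta$ fraction of the inputs.

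Take such an input $x\in L$, and let $W$ be its set of witnesses. For some $j\leqslant\ell+1$, the number $\mu=|W|2^{-j}$ lies in $(\frac14,\frac12]$. By pairwise independence, exactly one witness satisfies the first $j$ equations with probability at least $\mu(1-\mu)\geqslant\frac3{16}$. In that case the correct answers spell out this witness. Each trial therefore succeeds with probability at least $\frac3{16}-\frac1{16}=\frac18$. □

### 6.2. Balancing the message.

*Proof of Theorem 2.1.* Fix $L\in\mathrm{NP}$ and the target exponent $a$. Let $f$ and $\Lambda$ be as above. Choose an integer $a'\geqslant1$ such that $32\Lambda^2n^{-a'}\leqslant n^{-a}/2$ for large $n$.

Let $b$ be an integer to be fixed shortly. For an integer $0\leqslant\theta\leqslant n^{b-1}$, define

$$f_\theta(s,y,u)=\begin{cases}f(y)&\text{if }s=0,\\ \mathbf 1[\,u<2^n\theta/n^{b-1}\,]&\text{if }s=1.\end{cases}$$

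Here $s$ is a bit and $u\in\{0,\dots,2^n-1\}$. The input length $m$ of $f_\theta$ is polynomial in $n$ and does not depend on $b$. Fix $b$ so that

$$\alpha b\geqslant19a'+3\qquad\text{and}\qquad mn^{19a'+2}\leqslant n^b\ \text{ for large }n,$$

and set $c=b-19a'-2\geqslant1$.

Let $\theta^*$ be an integer nearest to $(1-\mathbb{E}f)\,n^{b-1}$. For large $n$,

$$\left|\mathbb{E}f_{\theta^*}-\tfrac12\right|\leqslant\tfrac14n^{1-b}+2^{-n}\leqslant n^{-(19a'+c+1)}.$$

So $f_{\theta^*}$ satisfies the density condition of Theorem 2.2 with parameters $a'$ and $c$.

We now define a language $L'$. Consider the lengths $N=n^b+\theta$ with $0\leqslant\theta\leqslant n^{b-1}$. Since $N<(n+1)^b$, the length $N$ determines both $n$ and $\theta$. At this length, for large $n$, let $L'$ be $\mathrm{Amp}(f_\theta)$ applied to a prefix of the input. Let $L'$ be empty at all other lengths. The code is explicit and monotone, and $f_\theta$ has short witnesses given $\theta$. Hence $L'\in\mathrm{NP}$.

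By hypothesis, $L'$ is solvable with success $\frac12+N^{-1+\alpha}$. Since $N\leqslant2n^b$ and $c\geqslant b(1-\alpha)+1$,

$$N^{-1+\alpha}\geqslant\tfrac12n^{-b(1-\alpha)}\geqslant n^{-c}.$$

Running this algorithm with random padding gives, for every $\theta$, a predictor for $\mathrm{Amp}(f_\theta)$ with error at most $\frac12-n^{-c}$.

To decide $L$ at length $n$, run the decoder of Theorem 2.2 polynomially many times for each of the $n^{b-1}+1$ values of $\theta$. With probability at least $1-2^{-n}$, some output predicts $f_{\theta^*}$ with error at most $n^{-a'}$. Turn each output into a predictor for $f$ by setting $s=0$ and choosing $u$ uniformly. This at most doubles the error of the good one.

Finally, apply Lemma 6.1 to the resulting list. The whole algorithm runs in polynomial time. For large $n$, its error is at most

$$2^{-n}+32\Lambda^2n^{-a'}+(7/8)^n\leqslant n^{-a}.\qquad\square$$
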